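\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\rr}{\mathbb R}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\by}{\mathbf y}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
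\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\diag}{diag}

\title{Homogenization of Dyson Brownian motion\\ down to time zero, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Landon and Xian compared two Dyson Brownian motions started from generalized Wigner matrices, with an error that diverges as $t\to0$. We show that, under a different coupling, the precision they reach at times of order one is available at every time, including $t=0$. The result concerns up to $N^\delta$ eigenvalues, lying in finitely many windows anywhere in the spectrum. The matrix entries may be discrete.

We give three applications. Every eigenvalue gap of every generalized Wigner matrix is within $N^{-1+\eps}$ of its Gaussian counterpart in Kolmogorov--Smirnov distance. For the largest eigenvalue the distance is $N^{-2/3+\eps}$ after recentering, and $N^{-1+\eps}$ after one further correction. Finally, the smallest gap of any real symmetric generalized Wigner matrix has the GOE limit law.
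\end{abstract}

\tableofcontents

\section{Introduction}

The most precise way to compare a Wigner matrix with a Gaussian ensemble is to run Dyson Brownian motion (DBM) from both and to homogenize the equation for the difference. This theory was built in the bulk in \cite{BEYY,LSY,Bou}, and Landon and Xian \cite{LX} extended it to the whole spectrum. After a time of order one, their estimate determines the eigenvalues up to a fraction $N^{-1+\eps}$ of the local spacing. It weakens at shorter times. It gives nothing at time zero, that is, for the matrix that one set out to study.

Two tools have been used to reach time zero. The reverse heat flow \cite{EPRSY} loses essentially nothing, but it requires entries with a smooth density. Moment matching \cite{TV} allows discrete entries. Zhang \cite{Zh} pushed it to the scale $N^{-3/2+\eps}$ for entries with sufficiently many atoms. The scale $N^{-3/2}$ is a natural barrier, since it is the distance that an eigenvalue moves when one entry of a sign matrix is flipped. Homogenization, however, is accurate to $N^{-5/3}$ at the edge and to $N^{-2}$ in the bulk.

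In this paper we reach time zero with precision $N^{-2+\eps}$, with no smoothness or support assumption. This has the following consequences.
\begin{enumerate}
\item[(i)] The dependence on time can be removed from the homogenization bound for local collections of eigenvalues.
\item[(ii)] The rate $N^{-1+\eps}$, proved in \cite{LX} for the top gap of a smooth ensemble, holds for all gaps of all generalized Wigner matrices.
\item[(iii)] A model-dependent shift improves the rate $N^{-1/3+\eps}$ for the largest eigenvalue to $N^{-2/3+\eps}$. This answers a question in \cite{LX}.
\item[(iv)] The smallest gap is universal in the real symmetric class, for example for sign matrices.
\end{enumerate}

\subsection{Homogenization at small times}

\begin{defn}\label{def:wig}
A real symmetric $(\beta=1)$ or complex Hermitian $(\beta=2)$ $N\times N$ matrix $H$ is a generalized Wigner matrix if the following hold. The entries on and above the diagonal are independent and centered, and $\pp[\sqrt N|H_{ij}|>r]\le C\e^{-r^c}$. The variances $S_{ij}=\ee|H_{ij}|^2$ lie in $[c/N,C/N]$, and the sums $\sum_iS_{ij}$ have a common value $1+O(N^{-1})$. If $\beta=2$, the real and imaginary parts of each off-diagonal entry are independent and have equal variance.

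We call $H$ a Wigner matrix if its variances are those of the GOE or GUE. We then put
\[
s_4=s_4(H):=\frac2{N^2}\sum_{i<j}\big(N^2\ee|H_{ij}|^4-4+\beta\big).
\]
\end{defn}

The factor $1+O(N^{-1})$ is there so that, as in \cite{LX}, the GOE belongs to the class. Eigenvalues are labeled in decreasing order. We write $G$ for a GOE or GUE matrix, independent of everything else. The classical locations $\gamma_k$ are given by $\frac1{2\pi}\int_{\gamma_k}^2\sqrt{4-x^2}\,\dd x=(k-\frac12)/N$, and $\rho_k:=\sqrt{4-\gamma_k^2}$. The spacing near $\gamma_k$ is of order $(N\rho_k)^{-1}$.

DBM is the system
\begin{equation}\label{eq:dbm}
\dd\lambda_i=\sqrt{\frac2{N\beta}}\,\dd B_i+\frac1N\sum_{j\ne i}\frac{\dd t}{\lambda_i-\lambda_j}-\frac{\lambda_i}2\,\dd t .
\end{equation}
If it starts from the spectrum of $H$, then at time $t$ it has the law of the spectrum of $\e^{-t/2}H+\sqrt{1-\e^{-t}}\,G$.

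Let $\lambda(t)$ and $\mu(t)$ be two solutions started from generalized Wigner matrices. When they share the same Brownian motions, the main theorem of \cite{LX} (Theorem \ref{thm:LX} below) identifies $\lambda_k(t)-\mu_k(t)$ with a regular function of $\gamma_k$, up to the error
\begin{equation}\label{eq:LXerr}
\frac{N^\eps}{N^2t\rho_k(t+\rho_k)^2}.
\end{equation}
The same quantity bounds the difference of their $k$th gaps. It exceeds the spacing when $t\le(N\rho_k^2)^{-1}$.

We call $\K\subset\{1,\dots,N\}$ \emph{$(m,\delta)$-admissible} if it is a union of at most $m$ integer intervals and $|\K|\le N^\delta$. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\eps>0$ there is a $\delta>0$ such that the following holds for all $m,D$ and all large $N$. Let $\lambda$ and $\mu$ solve \eqref{eq:dbm}, started from two generalized Wigner matrices of the same symmetry class. Let $t\in[0,1]$ and let $\K$ be $(m,\delta)$-admissible. There is a coupling of $\lambda(t)$ and $\mu(t)$ under which, with probability at least $1-N^{-D}$, for all $k,l\in\K$,
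\begin{equation}\label{eq:main}
|\lambda_k(t)-\mu_k(t)|\le\frac{N^\eps}N,\qquad
\big|(\lambda_k(t)-\mu_k(t))-(\lambda_l(t)-\mu_l(t))\big|\le\frac{N^\eps}N|\gamma_k-\gamma_l| .
\end{equation}
\end{thm}

For $l=k+1$, this replaces \eqref{eq:LXerr} by its value $N^\eps/(N^2\rho_k)$ at $t=1$. Taking $t=0$ couples any generalized Wigner matrix directly to the Gaussian ensemble. The exponent $-1$ is optimal in both inequalities, by Theorems \ref{thm:gap} and \ref{thm:edge} below.

Theorem \ref{thm:main} has two limitations. The coupling depends on $t$ and $\K$ and is not explicit; we make no claim that \eqref{eq:LXerr} can be improved for shared Brownian motions. We also do not know whether \eqref{eq:main} can hold for all $N$ indices at once.

We deduce Theorem \ref{thm:main} from the theorem of \cite{LX} at times $t\ge N^{-\eps}$ and the following substitute for the reverse heat flow. We write $\lambda_\K(H)=(\lambda_k(H))_{k\in\K}$.

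\begin{thm}\label{thm:extra}
For every $\eps>0$ there is a $\delta>0$ such that, for all $m,D$, the following holds with some constant $C$ and all large $N$. Let $H_0$ be a generalized Wigner matrix and let $\K$ be $(m,\delta)$-admissible. There are real numbers $c_1,\dots,c_J$ with $J\le C$, $\sum c_j=1$ and $\sum|c_j|\le C$, matrices
\[
H_j=\e^{-T_j/2}X_j+\sqrt{1-\e^{-T_j}}\,G,\qquad N^{-\eps}\le T_j\le\tfrac12,\qquad 1\le j\le J,
\]
with $X_j$ generalized Wigner, and random vectors $\by_0,\dots,\by_J\in\rr^\K$ with these properties.
\begin{enumerate}
\item[(i)] Each $\by_j$ can be coupled to $H_j$ so that $\pp[\|\by_j-\lambda_\K(H_j)\|_\infty>N^{-2+\eps}]\le N^{-D}$.
\item[(ii)] $|\ee F(\by_0)-\sum_{j\ge1}c_j\ee F(\by_j)|\le N^{-D}$ for all measurable $F$ with $|F|\le1$.
\item[(iii)] If $H_0$ is a Wigner matrix, then so is each $X_j$, and $\sum_{j\ge1}c_js_4(H_j)^p=s_4(H_0)^p+O(N^{-1})$ for $p=1,2$.
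\end{enumerate}
\end{thm}

\subsubsection{Discussion of methodology}

A sign matrix cannot be approximated well by one matrix with a large Gaussian component, because a two-point law is determined by its first four moments. We avoid this obstruction by allowing the $c_j$ to be negative. They come from Richardson extrapolation: a function with small $n$th derivative is determined at $t$ by its values at $t+h,\dots,t+nh$.

We increase the Gaussian component $t$ while holding three moments fixed. Each derivative in $t$ then acts as a sum of fourth derivatives in the entries, as in the four moment theorem \cite{TV}. For an arbitrary bounded function of a few eigenvalues, the Gaussian component itself bounds the cost of such a derivative by about $1+(Nt)^{-2}$. This is much less than $1/t$ when $N^{-2}\ll t\ll1$. A bounded number of extrapolations therefore leads from $t=N^{-2+\eps}$ to $t=N^{-\eps}$ (Section \ref{sec:time}).

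The remaining step, from $t=0$ to $t=N^{-2+\eps}$, crosses the scale $N^{-3/2}$ (Section \ref{sec:lattice}). We resample a small random set of entries. Up to an error $N^{-2+\eps}$, this adds a sum of independent terms to a small effective matrix, with weights that are products of eigenvector coordinates. We show that these weights are far from every lattice, so that the sum has an almost smooth law.

Finally, a signed combination does not give a coupling directly. Lemma \ref{lem:strassen} produces one at the cost of a logarithm.

\subsection{Quantitative universality}

In this subsection $\lambda$ is the spectrum of a generalized Wigner matrix $H$, and $\mu$ is that of $G$. The bounds hold for every $\eps>0$ and all large $N$.

\begin{thm}\label{thm:gap}
Let $d_k=\sup_r|\pp[\lambda_k-\lambda_{k+1}\le r]-\pp[\mu_k-\mu_{k+1}\le r]|$. Then
\[
\max_{1\le k<N}d_k\le N^{-1+\eps}.
\]
If $H$ is a Wigner matrix with $|s_4|\ge c>0$, then also $\max_kd_k\ge N^{-1-\eps}$.
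\end{thm}

For bulk indices, Zhang proved the rate $N^{-1/2+\eps}$ under a support condition. The upper bound above is conjectured in \cite[Section 1.3]{Zh}, and we obtain the strong form of that conjecture, which includes two-point laws.

Next let $L=N^{2/3}(\lambda_1-2)$ and $L_G=N^{2/3}(\mu_1-2)$, and let $F_N$ be the distribution function of $L_G$.

\begin{thm}\label{thm:edge}
Put $a=\ee L-\ee L_G$ and $v=\Var L-\Var L_G$. Then $|a|\le N^{-1/3+\eps}$, $|v|\le N^{-2/3+\eps}$, $\|F_N''\|_\infty\le N^\eps$, and
\begin{equation}\label{eq:edge}
\sup_r\Big|\pp[L-a\le r]-F_N(r)-\frac v2F_N''(r)\Big|\le N^{-1+\eps}.
\end{equation}
If $H$ is a Wigner matrix, then
\begin{equation}\label{eq:av}
a=s_4N^{-1/3}+O(N^{-5/6+\eps}),\qquad v=2s_4N^{-2/3}+O(N^{-1+\eps}).
\end{equation}
In particular $\sup_r|\pp[N^{2/3}(\lambda_1-2-s_4/N)\le r]-F_N(r)|\le N^{-2/3+\eps}$. If $|s_4|\ge c>0$, no centering brings this distance below $N^{-2/3-\eps}$.
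\end{thm}

\begin{thm}\label{thm:min}
Let $\beta=1$. For every $x>0$,
\[
\lim_{N\to\infty}\pp\Big[N^{3/2}\min_k(\lambda_k-\lambda_{k+1})>x\Big]=\e^{-x^2/16}.
\]
If the minimum is restricted to a deterministic set of indices, the probability differs from its GOE counterpart by $o(1)$.
\end{thm}

\subsection{Related literature}

The rate $N^{-1/3+\eps}$ for the largest eigenvalue is due to Schnelli and Xu \cite{SX1,SX2}. It was shown in \cite{LX} that the fourth cumulant shifts the edge and makes this rate optimal without recentering. Theorem \ref{thm:edge} transfers to $H$, up to a factor $N^\eps$, the $N^{-2/3}$ rates of convergence to the Tracy--Widom laws that are known for Gaussian ensembles \cite{JM}.

The smallest gap of the GOE was found by Feng, Tian and Wei \cite{FTW}. Its universality was proved for entries with a density in \cite{Bou}, and for complex entries with sufficiently many atoms in \cite{Zh}. The real discrete case is posed as a conjecture in \cite{Zh}, for bulk indices. Chen and Li \cite{CL} use homogenization to compare entire spectra in total variation, after adding a fixed amount of Gaussian noise.

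Several of our tools are borrowed. The effective matrix is that of des Cloizeaux \cite{dC}. The covering argument in Section \ref{sec:lattice} follows the method of Rudelson and Vershynin \cite{RV}, which was applied to eigenvectors of Wigner matrices in \cite{NTV}. That non-lattice weights improve Berry--Esseen bounds for discrete variables is the theme of \cite{KS}. The changes of variables in Section \ref{sec:gauss} are those behind the loop equations \cite{Jo}.

\section{Preliminaries}

\subsection{Notation}

Throughout, $\delta>0$ is small, $\K$ is $(m,\delta)$-admissible, and
\[
M:=N^\delta,\qquad Q:=M^{600}.
\]
An exponent $C$ in $Q^C$ is always an absolute constant, so $Q^C\le N^\eps$ once $\delta$ is small in terms of $\eps$. Other constants may depend on $\delta$, $m$, $D$, the order $n$ of a derivative, and the constants in Definition \ref{def:wig}. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability exceeds $1-N^{-D}$ for every $D$ and all large $N$.

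Let $\cH$ be the real space of symmetric or Hermitian matrices, with the Hilbert--Schmidt norm $\|\cdot\|$. Let $(E_\alpha)$ be the orthonormal basis formed by $e_ie_i^*$, $(e_ie_j^*+e_je_i^*)/\sqrt2$ and, if $\beta=2$, $\ii(e_ie_j^*-e_je_i^*)/\sqrt2$, for $i<j$. We write $\partial_\alpha$ for the derivative along $E_\alpha$. A generalized Wigner matrix is
\[
H=N^{-1/2}\sum_\alpha x_\alpha E_\alpha
\]
with independent real coordinates $x_\alpha$ of variance $v_\alpha\asymp1$. Those of $G$ are Gaussian with variance $2/\beta$. For a Wigner matrix, $s_4=(2N^2)^{-1}\sum\kappa_4(x_\alpha)$, where $\kappa_p$ is the $p$th cumulant and the sum is over off-diagonal $\alpha$.

For $z\in\rr^\K$ we put
\[
\|z\|_\Lip:=\max_k|z_k|+\max_{k\ne l}\frac{|z_k-z_l|}{|\gamma_k-\gamma_l|}\le CN\|z\|_\infty .
\]
The extrapolation weights are $\fc_r:=(-1)^{r-1}\binom nr$ for $1\le r\le n$.

\subsection{Rigidity and local laws}

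Let $H$ be a generalized Wigner matrix with normalized eigenvectors $u_k$. Let $R(z)=(H-z)^{-1}$ and $s_H=N^{-1}\Tr R$, and let $\msc$ be the Stieltjes transform of the semicircle law. By \cite{EYY}, for every $\delta>0$, w.o.p.,
\begin{equation}\label{eq:rig}
|\lambda_k-\gamma_k|\le\frac M{N\rho_k},\qquad |u_k(i)|^2\le\frac MN,\qquad |s_H(z)-\msc(z)|\le\frac M{N\operatorname{Im}z}
\end{equation}
for all $k,i$ and all $|z|\le10$ with $\operatorname{Im}z\ge N^{-1}$. We also use the isotropic law outside the spectrum \cite{BEKYY}. For deterministic unit vectors $u,u'$ and $|z|\le10$ at distance at least $Q^{-7}$ from $[-2,2]$, w.o.p.,
\begin{equation}\label{eq:iso}
|\langle u,(R(z)-\msc(z))u'\rangle|+|\langle u,(R(z)^2-\msc'(z))u'\rangle|\le Q^CN^{-1/2}.
\end{equation}
The bound for $R^2$ follows from the one for $R$ by Cauchy's formula.

Call $X\in\cH$ \emph{regular} if all entries of $(X-E-\ii/N)^{-1}$ are bounded by $M/2$ for all $E\in\rr$. Taking imaginary parts shows that a regular matrix has $|u_k(i)|^2\le M/N$, and has at most $M$ eigenvalues in any interval of length $1/N$.

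\begin{lem}\label{lem:reg}
A generalized Wigner matrix is regular w.o.p., and it remains so if a bounded number of its coordinates $x_\alpha$ are changed by at most $2M$.
\end{lem}

\begin{proof}
By the spectral theorem and \eqref{eq:rig} with $\delta/4$ in place of $\delta$, the resolvent entries are at most $M/4$. By the resolvent identity, a perturbation $W$ with $\sum|W_{ij}|\le1/M$ at most doubles this bound.
\end{proof}

\subsection{Homogenization at large times}

The following is \cite[Theorem 1.2]{LX}, with the leading term written as in Section 3 of that paper. Put
\[
K_t(x,y):=\frac{2\sinh(t/2)}{(x\cosh(t/2)-y)^2+(4-x^2)\sinh^2(t/2)} .
\]

\begin{thm}[Landon--Xian]\label{thm:LX}
Let $\lambda,\mu$ solve \eqref{eq:dbm} with the same Brownian motions, started from independent generalized Wigner matrices of the same class. For every $\eps>0$, w.o.p., for all $k$ and $t\in(0,1)$,
\[
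\Big|\lambda_k(t)-\mu_k(t)-\frac1N\sum_jK_t(\gamma_k,\gamma_j)\big(\lambda_j(0)-\mu_j(0)\big)\Big|\le\frac{N^\eps}{N^2t\rho_k(t+\rho_k)^2}.
\]
\end{thm}

On $[-2,2]^2$ the denominator of $K_t$ is at least $4(\cosh(t/2)-1)^2\ge t^4/16$. So for $Q^{-3}\le T\le1/2$, the kernel $K_T$ and its first derivatives are $O(Q^C)$. Moreover $\sum_j(N\rho_j)^{-1}\le C$, and $|\gamma_k-\gamma_l|\ge c/(N\rho_k)$ for $l\neq k$. Together with \eqref{eq:rig}, this gives
\begin{equation}\label{eq:large}
\|\lambda(T)-\mu(T)\|_\Lip\le Q^C/N\qquad\text{w.o.p.}
\end{equation}

\subsection{Effective matrices}

Fix a regular $X$ with orthonormal eigenvectors $u_a$, and put $|W|:=\max_{a,b}|\langle u_a,Wu_b\rangle|$.

For each $k\in\K$, choose a point in $[\lambda_k-1/N,\lambda_k]$ and a point in $[\lambda_k,\lambda_k+1/N]$, both at distance at least $(4MN)^{-1}$ from the spectrum of $X$. Regularity makes this possible. Let $I_j$ be the connected components of the union of the resulting intervals. Each has length at most $2M/N$, and together they contain at most $2M^2$ eigenvalues. Let $\mathcal C_j$ be the set of labels of the eigenvalues in $I_j$, and $P_j$ the corresponding spectral projection. Put
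\[
P=\sum_jP_j,\qquad \Pi W=\sum_jP_jWP_j,\qquad \cM=\Pi\cH .
\]
Thus $\Pi$ is the orthogonal projection onto $\cM$, and
\begin{equation}\label{eq:norms}
\begin{gathered}
\dim\cM\le4M^4,\qquad \|Pe_i\|^2\le2M^3/N,\qquad |E_\alpha|\le2M/N,\\
|W|\le\|W\|,\qquad \|\Pi W\|\le2M^2|W|,\qquad \pp\big[|G|>MN^{-1/2}\big]\le\e^{-M}.
\end{gathered}
\end{equation}
For $Z\in\cM$, label the eigenvalues of $X+Z$ on $\Ran P_j$ decreasingly by $\mathcal C_j$, and let $\Lambda(Z)\in\rr^\K$ consist of those with labels in $\K$. By Weyl's inequality, $\|\Lambda(Z)-\Lambda(Z')\|_\infty\le\|Z-Z'\|$.

\begin{lem}\label{lem:eff}
There is a holomorphic map $\cR$ from the set $\{|W|<M^{-10}/N\}$ in the complexification of $\cH$ to the complexification of $\cM$, with $\|\cR(W)\|\le M^{23}N|W|^2$. For $W\in\cH$ in this set, $\cR(W)\in\cM$ and
\[
\lambda_\K(X+W)=\Lambda\big(\Pi W+\cR(W)\big).
\]
\end{lem}

\begin{proof}
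Let $\Gamma_j$ be the circle with diameter $I_j$, and $z_j$ its center. For $z\in\Gamma_j$, regularity gives $|\lambda_a-z|^{-1}\le4MN$ and $\sum_a|\lambda_a-z|^{-1}\le M^3N$. The Neumann series therefore converges entrywise in the basis $(u_a)$, and
\[
|(X+W-z)^{-1}-(X-z)^{-1}|\le32M^2N^2|W|\le32M^{-8}N .
\]
Let $P_j(W)=-(2\pi\ii)^{-1}\oint_{\Gamma_j}(X+W-z)^{-1}\dd z$. On $\Ran P_j$ define
\[
S=P_jP_j(W)P_j,\qquad B=P_j(X+W-z_j)P_j(W)P_j,\qquad h_j(W)=z_j+S^{-1/2}BS^{-1/2}.
\]
The contour integrals give $\|S-1\|_{\rm op}\le1/2$ and $\|B\|_{\rm op}\le2M/N$. So $h_j$ is holomorphic and $\|h_j-z_j\|_{\rm op}\le4M/N$.

If $W\in\cH$, no eigenvalue of $X+\theta W$ crosses $\Gamma_j$ for $0\le\theta\le1$. The map $P_j(W)P_jS^{-1/2}$ is an isometry of $\Ran P_j$ onto $\Ran P_j(W)$, and it conjugates $h_j(W)$ to the restriction of $X+W$. Hence the eigenvalues of $h_j(W)$ are $\lambda_a(X+W)$, $a\in\mathcal C_j$.

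The derivative of a family of projections has vanishing diagonal blocks, so $h_j(W)=P_j(X+W)P_j+O(|W|^2)$. Put $\cR(W)=\sum_j(h_j(W)-P_j(X+W)P_j)$. Cauchy's estimate on the complex line through $W$ bounds its operator norm by $C(M/N)(M^{10}N|W|)^2$. Its rank is at most $2M^2$, and the claim follows.
\end{proof}

\section{Extrapolation in the Gaussian component}\label{sec:time}

In this section $F:\rr^\K\to[-1,1]$ is an arbitrary measurable function. All bounds are uniform in $F$.

\subsection{Regularity in the matrix entries}

Let $\Psi_\tau(X):=\ee F(\lambda_\K(X+\sqrt\tau G))$. This is a Gaussian convolution, so for $\tau\ge N^{-2}$ its $n$th derivatives are $O(N^{2n})$ everywhere. At regular matrices they are much smaller.

\begin{lem}\label{lem:space}
If $X$ is regular and $N^{-2}\le\tau\le M^{-100}/N$, then
\[
|\partial_{\alpha_1}\cdots\partial_{\alpha_n}\Psi_\tau(X)|\le C\Delta^n,\qquad \Delta:=M^{24}(N\tau)^{-1/2}.
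\]
\end{lem}

\begin{proof}
Let $\sigma=\sqrt{\tau/N}\le M^{-50}/N$. Write $\sqrt\tau G=\sigma(Y+Y')$ with $Y\in\cM$ and $Y'\in\cM^\perp$. These are independent, and $Y$ has density $p(y)=c\exp(-\beta\Tr y^2/4)$. By \eqref{eq:norms}, $\|Y\|\le M^3$ and $|Y'|\le M$ outside an event of probability $C\e^{-M}$.

Fix $Y'$ with $|Y'|\le M$. For $w\in\mathbb C^n$ with $\max|w_i|<1/\Delta$, let $W(w)=\sum_iw_iE_{\alpha_i}$. For $y$ in the complexification of $\cM$ with $\|y\|\le4M^3$, let
\[
\mathcal T_w(y)=y+\sigma^{-1}\big(\Pi W(w)+\cR(W(w)+\sigma y+\sigma Y')\big).
\]
We have $\|\Pi W(w)\|\le4nM^{-21}\sigma$, and the argument of $\cR$ has $|\cdot|\le5M^3\sigma$. Lemma \ref{lem:eff} therefore gives $\|\mathcal T_w(y)-y\|\le M^{-20}$. By Cauchy's estimate, the differential of $\mathcal T_w-\mathrm{id}$ has operator norm at most $M^{-20}$ on $\|y\|\le3M^3$.

By the contraction principle, $\mathcal T_w$ has an inverse $\mathcal S_w(z)$ on $\|z\|\le2M^3$, holomorphic in $(w,z)$. It satisfies $\|\mathcal S_w(z)-z\|\le M^{-20}$ and $\|\dd\mathcal S_w-1\|_{\rm op}\le2M^{-20}$. Since $\dim\cM\le4M^4$, for real $z$ we get $|\det\dd\mathcal S_w(z)|\le2$ and $|p(\mathcal S_w(z))|\le2p(z)$. Hence
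\[
\widetilde\Psi(w):=\ee\Big[\mathbf 1_{|Y'|\le M}\int_{z\in\cM,\ \|z\|\le2M^3}F(\Lambda(\sigma z))\,p(\mathcal S_w(z))\det\dd\mathcal S_w(z)\,\dd z\Big]
\]
is holomorphic and bounded by $4$. Its $n$th derivatives at $0$ are thus $O(\Delta^n)$.

For real $w$, Lemma \ref{lem:eff} and the substitution $z=\mathcal T_w(Y)$ give $\Psi_\tau(X+W(w))=\widetilde\Psi(w)+O(\e^{-M})$. Near $w=0$, the derivatives of order $n+1$ of both functions are bounded by a power of $N$. Comparing with difference quotients of step $\e^{-\sqrt M}$ shows that their $n$th derivatives at $0$ differ by $o(1)$. As $\Delta\ge1$, this proves the lemma.
\end{proof}

\subsection{Regularity in time}

Let $H$ be a generalized Wigner matrix and let $\nu_\alpha$ be the law of $x_\alpha$. Fix a constant $\fb$ with $2/(\beta\fb)\le v_\alpha/2$ for all $\alpha$. Let $\nu'_\alpha$ be the centered two-point law with variance $v_\alpha-2/(\beta\fb)$ and the same third moment as $\nu_\alpha$. Its atoms are uniformly bounded.

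For $0\le t\le1/\fb$, let $X^t$ have independent coordinates with laws $\pi_{\alpha,t}=(1-\fb t)\nu_\alpha+\fb t\nu_\alpha'$. Fix $s\in[Q^2N^{-2},N^{-1}]$ and put
\[
H^{s,t}:=X^t+\sqrt{s+t}\,G,\qquad \Phi(t):=\ee F(\lambda_\K(H^{s,t})).
\]
The first three moments of the entries of $H^{s,t}$ do not depend on $t$, and $H^{s,0}=H+\sqrt sG$.

\begin{lem}\label{lem:time}
We have $|\Phi^{(n)}(t)|\le C\big[Q^{1/2}\big(1+(N(s+t))^{-2}\big)\big]^n$.
\end{lem}

\begin{proof}
Let $\phi_u$ be the centered Gaussian density of variance $2u/\beta$, so that $\partial_u\phi_u=\phi_u''/\beta$. We drop the index $\alpha$ for the moment. A coordinate of $H^{s,t}$ has law $\phi_{s+t}*\pi_t$.

Call a signed measure \emph{tame} if its total variation is bounded and has stretched exponential tails, uniformly in all parameters. By Taylor's formula, a tame measure with zero mass and zero first moment is the second derivative of a tame measure. So $\fb(\nu'-\nu)=\omega''$ with $\omega$ tame. By the choice of $\nu'$, the measure $\omega$ has mass $-1/\beta$ and zero first moment. Now
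\[
\partial_t^j(\phi_{s+t}*\pi_t)=\phi_{s+t}*\partial^{2j}\big(\beta^{-j}\pi_t+j\beta^{1-j}\omega\big).
\]
For $j=1$, the measure in parentheses again has zero mass and first moment. Therefore, for every $j\ge1$,
\begin{equation}\label{eq:four}
\partial_t^j(\phi_{s+t}*\pi_t)=\phi_{s+t}*\partial^{\max(4,2j)}\omega_j\qquad\text{with $\omega_j$ tame.}
\end{equation}

Put $\tau=\min(s+t,M^{-100}/N)$ and let $\Delta$ be as in Lemma \ref{lem:space}. Then $1\le\Delta\le\sqrt N$. Expand $\Phi^{(n)}$ by the Leibniz rule. Each term differentiates a set $A$ of at most $n$ coordinates, and there are $O(N^{2q})$ terms with $|A|=q$. By \eqref{eq:four}, a term has the form
\[
\int\ee\Big[\prod_{\alpha\in A}(N^{-1/2}\partial_\alpha)^{p_\alpha}\,\Psi_\tau\big(X^{t,y}+\sqrt{s+t-\tau}\,G\big)\Big]\prod_{\alpha\in A}\omega_{\alpha}(\dd y_\alpha),\qquad p_\alpha\ge4 .
\]
Here the $\omega_\alpha$ are tame, and $X^{t,y}$ is $X^t$ with its coordinates in $A$ set equal to $y_\alpha$.

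The matrix $X^t+\sqrt{s+t-\tau}\,G$ is generalized Wigner, because $|s-\tau|\le1/N$. By Lemma \ref{lem:reg}, the argument of $\Psi_\tau$ is regular w.o.p.\ when all $|y_\alpha|\le M$. The other values of $y$ and the exceptional event are negligible, by the crude bound on the derivatives of $\Psi_\tau$. Lemma \ref{lem:space} now bounds the term by $C(\Delta/\sqrt N)^{4q}$. Summing gives $|\Phi^{(n)}(t)|\le C\Delta^{4n}$. Finally, $\Delta^4\le M^{296}(1+(N(s+t))^{-2})$.
\end{proof}

\begin{prop}\label{prop:time}
There are a bounded number of bounded coefficients $c_i$ and times $t_i$, independent of $F$, such that $Q^{-2}\le s+t_i\le Q^{-1}$ and
\[
\Big|\Phi(0)-\sum_ic_i\Phi(t_i)\Big|\le CQ^{-n}.
\]
Moreover $\sum_ic_iq(t_i)=q(0)$ for every polynomial $q$ of degree less than $n$.
\end{prop}

\begin{proof}
Suppose $s+t<Q^{-2}$, and put $h=Q^{1/2}(s+t)$. Since $s+t\ge Q^2N^{-2}$, we have $hQ^{1/2}(1+(N(s+t))^{-2})\le2/Q$. By Lemma \ref{lem:time},
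\[
\Phi(t)=\sum_{r=1}^n\fc_r\Phi(t+rh)+O(Q^{-n}).
\]
This identity is exact for polynomials of degree less than $n$. Apply it at $t=0$, and then at every new node that still has $s+t<Q^{-2}$. Each step multiplies $s+t$ by at least $Q^{1/2}$, so the process stops after $O(1/\delta)$ rounds.
\end{proof}

\section{Smoothing below the scale $N^{-3/2}$}\label{sec:lattice}

In this section $H$ is a generalized Wigner matrix. The objects $P$, $\Pi$, $\cM$ and $\Lambda$ are those attached to $X=H$. Let $x_\alpha'$ be an independent copy of $x_\alpha$, and put
\[
\psi_\alpha(y):=1-|\ee\e^{\ii yx_\alpha}|^2=\ee\big[1-\cos(y(x_\alpha-x_\alpha'))\big].
\]
This function is even. For some $c_0>0$ we have
\begin{equation}\label{eq:psi}
\psi_\alpha(y-y')\le2\psi_\alpha(y)+2\psi_\alpha(y'),\qquad \psi_\alpha(y)\ge c_0y^2\quad\text{for }|y|\le c_0 .
\end{equation}

\subsection{Eigenvectors are far from lattices}

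For a vector $y$ and a column index $j$, let $\psi^{(j)}(y)=\sum_\alpha\psi_\alpha(y_\alpha)$, summed over the off-diagonal coordinates $\alpha$ in column $j$. Here $y_\alpha$ is $\operatorname{Re}y_i$ or $\operatorname{Im}y_i$, according as $\alpha$ is the real or the imaginary coordinate of the entry $(i,j)$.

\begin{lem}\label{lem:net}
With overwhelming probability, $\psi^{(j)}(y)>NQ^{-2}/4$ for all $j$ and all $y\in\Ran P$ with
\[
M^{-4}\le N^{-1/2}\|y\|\le N^{1/2}M^2Q^{-2}.
\]
\end{lem}

\begin{proof}
We work on the event that $H$ is regular and \eqref{eq:rig} holds. By a union bound, we may fix $j$ and assume $U\le N^{-1/2}\|y\|\le2U$ for a fixed $U$ in the stated range. Put
\[
\theta:=(QU)^{-1}\in[N^{-1/2}QM^{-2},\,M^4Q^{-1}].
\]

\emph{Step 1: approximate eigenvectors.} Assign each cluster $\mathcal C_i$ to one of the intervals of $\K$ that it meets. By rigidity, the eigenvalues assigned to one interval lie within $N^{-1/2}$ of a deterministic energy. So any nonzero $y\in\Ran P$ is a linear combination of $p\le m$ orthonormal vectors $v_l$ with
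\[
\|v_l\|_\infty^2\le2M^3/N,\qquad \|(H-\mathcal E_l)v_l\|\le N^{-1/2}.
\]
By another union bound, we may fix $p$ and the energies $\mathcal E_l\in[-2,2]$.

Let $\mathcal V$ be the deterministic set of orthonormal tuples $(v_1,\dots,v_p)$ with $\|v_l\|_\infty^2\le2M^3/N$ whose span contains a $y$ with $U\le N^{-1/2}\|y\|\le2U$ and $\psi^{(j)}(y)\le NQ^{-2}/4$. We must show that, w.o.p., no tuple in $\mathcal V$ has $\max_l\|(H-\mathcal E_l)v_l\|\le N^{-1/2}$.

\emph{Step 2: a net.} By \eqref{eq:psi}, two points of $\{\psi_\alpha\le Q^{-2}\}$ are either within $C/Q$ of each other or more than $c_0$ apart. So this set lies within $C/Q$ of a $c_0$-separated set.

For $y$ as above, all but at most $N/2$ of its $\beta N$ real coordinates lie in such sets. Round these coordinates to the separated sets, and round the others to $Q^{-1}\mathbb Z$. There are at most $4^N$ choices for the exceptional coordinates. Comparing volumes in a ball of radius $C(U+1)\sqrt N$, we find that the number of rounded vectors is at most
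\[
(C(U+1))^{\beta N}Q^{N/2}\le(CM^4/Q)^{\beta N}Q^{N/2}\theta^{-\beta N}\le Q^{-N/3}\theta^{-\beta N}.
\]
The rounding error is at most $C\sqrt N/Q=C\theta U\sqrt N$.

Some $v_l$ has a coefficient of modulus at least $U\sqrt{N/m}$ in $y$. It is determined to within $C\theta$ by the rounding of $y$, together with $\theta$-approximations of the other $p-1$ vectors and of the $p$ coefficients divided by $U\sqrt N$. Hence $\mathcal V$ has a $C\theta$-net, contained in $\mathcal V$, of size at most
\begin{equation}\label{eq:netsize}
C^NQ^{-N/3}\theta^{-\beta pN}.
\end{equation}
Since $\|H\|_{\rm op}\le3$ and $\theta\ge N^{-1/2}$, it suffices to exclude net points with $\max_l\|(H-\mathcal E_l)v_l\|\le C\theta$.

\emph{Step 3: one net point.} Fix a tuple in $\mathcal V$, and let $\varkappa=30\delta/m$. There is a set $J$ of at most $2\varkappa N$ indices such that the Gram matrix of the restrictions $v_l|_J$ is at least $\varkappa/2$. Indeed, if each index is kept independently with probability $\varkappa$, the Gram matrix has mean $\varkappa I$ and its entries have variance $O(M^3/N)$.

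Condition on all entries of $H$ except the $H_{ik}$ with $i\notin J$, $k\in J$, and their transposes. The vectors
\[
\zeta_i:=\sqrt N\big(((H-\mathcal E_l)v_l)_i\big)_{l\le p}\in\rr^{\beta p},\qquad i\notin J,
\]
are then independent. For $\|\xi\|\le1/\theta$, the numbers $w_k=\sum_l\bar\xi_lv_l(k)$ are $O(M^4/Q)$. By \eqref{eq:psi}, the characteristic function of $\zeta_i$ at $\xi$ is therefore at most
\[
\exp\Big(-c\sum_{k\in J}|w_k|^2\Big)\le\exp(-c\varkappa\|\xi\|^2/2)
\]
in modulus. Esseen's concentration inequality \cite{Es} gives $\pp[\|\zeta_i\|\le K\theta]\le C_K\theta^{\beta p}$ for each fixed $K$.

If $\max_l\|(H-\mathcal E_l)v_l\|\le C\theta$, then $\sum_i\|\zeta_i\|^2\le CN\theta^2$. So, for a suitable constant $K$, at least $(1-3\varkappa)N$ indices $i\notin J$ have $\|\zeta_i\|\le K\theta$. This has probability at most $C^N\theta^{\beta p(1-3\varkappa)N}$. Multiplying by \eqref{eq:netsize} and using $\theta^{-\beta}\le N$, we obtain the bound
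\[
C^NQ^{-N/3}N^{3\varkappa mN}=\big(CQ^{-1/3+3/20}\big)^N\le\e^{-N}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:cramer}
With overwhelming probability, every $A=\sum A_\alpha E_\alpha\in\cM$ with $N^{3/2}Q^{-2}\le\|A\|\le N^2Q^{-2}$ satisfies
\[
\sum_\alpha\psi_\alpha(N^{-1/2}A_\alpha)\ge c_0N^2Q^{-4}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:norms}, $|A_\alpha|\le\|A\|\|\Pi E_\alpha\|\le4M^3\|A\|/N$. If $\|A\|\le N^{3/2}M^{-4}$, all the arguments are at most $4/M$. Then \eqref{eq:psi} bounds the sum below by $c_0\|A\|^2/N$, which suffices.

Now let $\|A\|\ge N^{3/2}M^{-4}$. Each column satisfies $\|Ae_j\|^2\le\|A\|^2\|Pe_j\|^2\le2M^3\|A\|^2/N$. So at least $N/(4M^3)$ columns have $\|Ae_j\|^2\ge\|A\|^2/(2N)$. For these, $y=\sqrt{2/N}Ae_j$ satisfies the hypothesis of Lemma \ref{lem:net}, and $y_\alpha=\pm N^{-1/2}A_\alpha$. Each $\alpha$ belongs to at most two columns, so the sum is at least $N^2/(32M^3Q^2)$.
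\end{proof}

\subsection{Resampling}

\begin{prop}\label{prop:lattice}
Let $s_r=r^2Q^2N^{-2}$ for $0\le r\le n$. There are random vectors $\by_r\in\rr^\K$ such that $\by_r$ can be coupled to $\lambda_\K(H+\sqrt{s_r}G)$ with $\ell^\infty$ distance at most $Q^{13}N^{-2}$ w.o.p., and
\[
\Big|\ee F(\by_0)-\sum_{r=1}^n\fc_r\ee F(\by_r)\Big|\le CQ^{-n/2}\qquad\text{for all measurable $F$ with }|F|\le1 .
\]
\end{prop}

\begin{proof}
Let $b_\alpha$ be independent Bernoulli variables with mean $\varpi=Q^6N^{-2}$, and put
\[
W=N^{-1/2}\sum_\alpha b_\alpha(x_\alpha'-x_\alpha)E_\alpha .
\]
Then $H+W$ has the same law as $H$. If $H$ is not regular or the conclusion of Lemma \ref{lem:cramer} fails, set all $\by_r=0$. Otherwise, let $g$ be an independent standard Gaussian vector in $\cM$, and put
\[
Z=\Pi W+Q^3N^{-2}g,\qquad h=QN^{-1}\Pi G,\qquad \by_r=\Lambda(Z+rh).
\]
With overwhelming probability, at most $2Q^6$ of the $b_\alpha$ are nonzero and all $|x_\alpha|,|x_\alpha'|\le M$. Then \eqref{eq:norms} gives, w.o.p.,
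\[
|W+\sqrt{s_r}G|\le M^3Q^6N^{-3/2},\qquad \|g\|\le M^3,\qquad \|h\|\le M^3QN^{-3/2}.
\]
By Lemma \ref{lem:eff}, $\by_r$ is within $Q^{13}N^{-2}$ of $\lambda_\K(H+W+\sqrt{s_r}G)$. This is the first claim.

For the second, condition on such an $H$ and on $h$ with $0<\|h\|\le M^3QN^{-3/2}$. Let $p$ be the density of $Z$ on $\cM$, and let $\varrho=N^{3/2}Q^{-2}$. For $\varrho\le\|A\|\le N^2Q^{-2}$, Lemma \ref{lem:cramer} gives
\[
|\hat p(A)|\le\prod_\alpha\Big(1-\varpi+\varpi\big|\ee\e^{\ii N^{-1/2}A_\alpha x_\alpha'}\big|\Big)\le\exp\Big(-\frac\varpi2\sum_\alpha\psi_\alpha(N^{-1/2}A_\alpha)\Big)\le\e^{-Q}.
\]
For larger $A$ we use the Gaussian factor $\exp(-Q^6N^{-4}\|A\|^2/2)$. Since $\dim\cM\le4M^4$,
\begin{equation}\label{eq:high}
\int_{\|A\|\ge\varrho}|\hat p(A)|\,\dd A\le(CN^2)^{4M^4}\big(\e^{-Q}+\e^{-Q^2/4}\big)\le\e^{-Q/2}.
\end{equation}

Fix a Schwartz function $k$ on $\rr$ with $0\le\hat k\le1$ and $\hat k=1$ on $[-1,1]$. Let $p_1$ be the convolution of $p$ with $\varrho k(\varrho\,\cdot)$ along the direction of $h$. By \eqref{eq:high}, $\|p-p_1\|_\infty\le\e^{-Q/2}$. Also
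\[
\Big\|p_1-\sum_r\fc_rp_1(\cdot-rh)\Big\|_{L^1}\le(\varrho\|h\|)^n\|k^{(n)}\|_{L^1}\le CQ^{-n/2}.
\]
Test these two bounds against $F(\Lambda(z))\mathbf 1_{\|z\|\le1}$, and note that unit balls have volume at most $6$ in every dimension. The cutoff is harmless, since all $\|Z+rh\|\le1$ w.o.p. Integrating over $H$ and $h$ completes the proof.
\end{proof}

\section{Homogenization down to time zero}

\subsection{Proof of Theorem \ref{thm:extra}}

We prove the theorem with $Q^{14}N^{-2}$ in place of $N^{-2+\eps}$ and with $T_j\ge Q^{-3}$. Let $H=H_0$, and take $n\ge5$ large in terms of $D$ and $\delta$.

Proposition \ref{prop:lattice} provides $\by_0$. It expresses the law of $\by_0$ through the laws of vectors that are close to $\lambda_\K(H^{s_r,0})$, $1\le r\le n$. Disintegrate the $r$th coupling. After a change on a negligible event, the $r$th law is the image of the law of $\lambda_\K(H^{s_r,0})$ under a Markov kernel that moves every point by at most $Q^{13}N^{-2}$ in $\ell^\infty$.

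By Proposition \ref{prop:time}, the law of $\lambda_\K(H^{s_r,0})$ is within $CQ^{-n}$ in total variation of a bounded affine combination of the laws of $\lambda_\K(H^{s_r,t_i})$. Markov kernels contract total variation. So (ii) holds if, for $j=(r,i)$, we let $\by_j$ be the image of $\lambda_\K(H^{s_r,t_i})$ under the $r$th kernel, and let $c_j$ be the product of the two coefficients.

Writing $s=s_r$ and $t=t_i$, put
\[
H_j=\frac{H^{s,t}}{\sqrt{1+s}},\qquad X_j=\frac{X^t}{\sqrt{1-t}},\qquad \e^{-T_j}=\frac{1-t}{1+s}.
\]
These have the required form, since the coordinates of $X^t$ have variance $v_\alpha-2t/\beta$. The rescaling moves the eigenvalues by $O(s)$ w.o.p., so (i) holds.

If $v_\alpha=2/\beta$ for all $\alpha$, then $X_j$ is a Wigner matrix. The fourth cumulant of $\pi_{\alpha,t}$ is a polynomial of degree at most $2$ in $t$, so (iii) follows from the last assertion of Proposition \ref{prop:time}. \qed

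\subsection{From signed combinations to couplings}

Say that two probability measures on a finite-dimensional normed space are \emph{$(\ell,\eta)$-close} if they have a coupling in which the distance exceeds $\ell$ with probability at most $\eta$.

\begin{lem}\label{lem:strassen}
Let $\sum c_j=1$, $\sum|c_j|\le C_0$ and $0<\eta<1/2$. Suppose that $\sup_A|\pi(A)-\sum c_j\pi_j(A)|\le\eta$ and that each $\pi_j$ is $(\ell,\eta)$-close to $\nu$. Then $\pi$ is $(C\ell\log(1/\eta),C\eta)$-close to $\nu$, where $C$ depends only on $C_0$.
\end{lem}

\begin{proof}
Let $A$ be closed, let $A^r$ be its closed $r$-neighborhood, and put $f_i=\nu(A^{2i\ell})$. For every $j$,
\[
f_i-\eta\le\pi_j(A^{(2i+1)\ell})\le f_{i+1}+\eta .
\]
Therefore
\[
\pi(A)\le\pi(A^{(2i+1)\ell})\le f_{i+1}+C_0(f_{i+1}-f_i)+(C_0+1)\eta .
\]
With $h_i=\pi(A)-(C_0+1)\eta-f_i$, this reads $h_{i+1}\le\frac{C_0}{1+C_0}h_i$. Since $h_0\le1$, we have $h_i\le\eta$ for $i=\lceil(1+C_0)\log(1/\eta)\rceil$. Thus $\pi(A)\le\nu(A^{2i\ell})+(C_0+2)\eta$ for all closed $A$. By Strassen's theorem \cite{St}, this implies the claim.
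\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the norm $\|\cdot\|_\Lip$. Let $H_0$ be a generalized Wigner matrix, apply Theorem \ref{thm:extra}, and let $\nu$ be the law of $\lambda_\K(G)$.

The Gaussian spectrum is stationary for DBM. So \eqref{eq:large}, part (i) of the theorem and the bound $\|\cdot\|_\Lip\le CN\|\cdot\|_\infty$ show that each $\by_j$ with $j\ge1$ is $(Q^C/N,2N^{-D})$-close to $\nu$. By Lemma \ref{lem:strassen}, the vector $\by_0$, and hence $\lambda_\K(H_0)$, is $(Q^C/N,CN^{-D})$-close to $\nu$.

Both $\lambda(t)$ and $\mu(t)$ are distributed as spectra of generalized Wigner matrices, with constants uniform in $t$. Gluing their two couplings to $\nu$ proves the theorem. \qed

\section{Quantitative universality}

\subsection{Regularity for Gaussian ensembles}\label{sec:gauss}

Fix $Q^{-3}\le T\le1/2$ and put $z_T=2\cosh(T/2)\ge2+T^2/4$. Choose $f$ supported in $[-3,3]$, with $\|f^{(j)}\|_\infty\le C_jQ^{C(j+1)}$ and
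\[
f(y)=\frac{2\sinh(T/2)}{z_T-y}\qquad\text{for }|y|\le2+T^2/8 .
\]
Then $f'=K_T(2,\cdot)$ on $[-2,2]$. Put
\[
\zeta(X)=\Tr f(X)-\sum_jf(\gamma_j),\qquad \eta(X)=N^{-1/3}\zeta(X).
\]
By rigidity, $|\zeta(X)|\le Q^C$ w.o.p.\ for a generalized Wigner matrix $X$. The Fourier representation of $f$ and Duhamel's formula give, for all $X,A\in\cH$ and $j\ge1$,
\begin{equation}\label{eq:duh}
|\partial_s^j\zeta(X+sA)|\le C_j(Q^C\|A\|_{\rm tr})^j .
\end{equation}
Let $\mu$ be the spectrum of $G$, let $G'$ be an independent copy of $G$, and put
\[
\Xi:=L_G-\eta\big(\e^{-T/2}\diag\mu+\sqrt{1-\e^{-T}}\,G'\big).
\]
We write $\varphi_Y$ for the characteristic function of $Y$.

\begin{lem}\label{lem:gauss}
\begin{enumerate}
\item[(a)] For $k<N$ and every interval $I$, $\pp[\mu_k-\mu_{k+1}\in I]\le M^4N\rho_k|I|$.
\item[(b)] For all $n$ and $\xi$, $|\varphi_{L_G}(\xi)|\le C(M^4/|\xi|)^n$. Hence $\|F_N^{(j)}\|_\infty\le C_jM^{4j}$.
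\item[(c)] For every $D$ and $M^5\le|\xi|\le N$, $|\varphi_\Xi(\xi)|\le CN^{-D}$.
\end{enumerate}
\end{lem}

\begin{proof}
The density of $\mu$ is proportional to $\prod_{i<j}(\mu_i-\mu_j)^\beta\exp(-\beta N\sum\mu_i^2/4)$. Put $w=M/(N\rho_k)$. Since $N\rho_k^3\ge c$, on the event \eqref{eq:rig} we have
\begin{equation}\label{eq:loc}
|s_G(E+\ii w)+E/2|\le CM\rho_k\qquad\text{for }|E-\mu_k|\le3w .
\end{equation}
In particular $\cN=\{j:|\mu_j-\mu_k|\le3w\}$ has at most $CM^2$ elements. If $|\mu_i-\mu_k|\le2w$, then
\begin{equation}\label{eq:far}
\sum_{j\notin\cN}\frac1{\mu_i-\mu_j}=-N\operatorname{Re}s_G(\mu_i+\ii w)+O\big(N\operatorname{Im}s_G(\mu_i+\ii w)\big)=\frac{N\mu_i}2+O(MN\rho_k).
\end{equation}
Let $\chi:\rr\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For a vector field $V$ put
\[
\cJ=\operatorname{div}V+\beta\sum_{i<j}q_{ij}-\frac{\beta N}2\sum_iV_i\mu_i,\qquad q_{ij}=\frac{V_i-V_j}{\mu_i-\mu_j}.
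\]

(a) Take $V_i=\mathbf 1_{i\le k}\,\chi((\mu_i-\mu_k)/w)$. Then $q_{ij}\ge-C/w$ for all pairs. We use this for pairs in $\cN$, and \eqref{eq:far} for the other pairs. This gives $\cJ\ge-CM^3N\rho_k$ on the event \eqref{eq:rig}. Off that event, $\cJ\ge-CN^3(1+\max|\mu_i|)$.

Let $h(x)=|I\cap(-\infty,x]|$. The density vanishes on the boundary of the ordered sector, and $V_k-V_{k+1}=1$. Integration by parts gives
\[
\pp[\mu_k-\mu_{k+1}\in I]=-\ee[h(\mu_k-\mu_{k+1})\cJ]\le CM^3N\rho_k|I| .
\]

(b), (c) Take $k=1$ and $V_i=\chi((\mu_i-\mu_1)/w)$, and let $\sigma=sN^{-2/3}$. For small real $s$, the map $\mu\mapsto\mu+\sigma V(\mu)$ is a diffeomorphism of the ordered sector that increases $L_G$ by $s$. The ratio of the densities, times the Jacobian, is
\[
J_s=\prod_i\Big(1+\frac\sigma w\chi'\Big(\frac{\mu_i-\mu_1}w\Big)\Big)\prod_{i<j}(1+\sigma q_{ij})^\beta\exp\Big(-\frac{\beta N}4\sum_i(2\sigma V_i\mu_i+\sigma^2V_i^2)\Big).
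\]
Now $|q_{ij}|\le C/(w+|\mu_i-\mu_j|)$. On the event \eqref{eq:rig}, the bounds \eqref{eq:loc} and \eqref{eq:far} give $|\cJ|\le CM^3N^{2/3}$ and $\sum q_{ij}^2\le CM^2N^{4/3}$. For complex $|s|\le M^{-4}$ we get
\[
\log J_s=\sigma\cJ+O(|s|^2M^2)=O(1).
\]
Hence $|\partial_s^jJ_s|\le C_jM^{4j}$ at $s=0$.

Let $\eta_s$ be the value of the $\eta$-term of $\Xi$ at $\mu+\sigma V$. On the same event $\sum_iV_i\le CM^2$, so \eqref{eq:duh} gives $|\partial_s^j\eta_s|\le N^{-1/2}$ for each $j\ge1$. Off the event, all these derivatives are bounded by polynomials in $N$ and $\max|\mu_i|$. The change of variables gives
\[
\e^{-\ii\xi s}\varphi_\Xi(\xi)=\ee\big[J_s\e^{\ii\xi(L_G-\eta_s)}\big].
\]
Differentiating $n$ times at $s=0$, we obtain
\[
|\xi|^n|\varphi_\Xi(\xi)|\le C(M^4+|\xi|N^{-1/2})^n+C(1+|\xi|)^nN^{-D}.
\]
Taking $n$ large proves (c). With $\eta$ replaced by $0$, no factor of $\xi$ appears on the right, and this proves (b).
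\end{proof}

\subsection{Proof of Theorem \ref{thm:edge}}

Put $b=\frac12(v+a^2)=\frac12(\ee(L-\ee L_G)^2-\Var L_G)$. Both $a$ and $b$ are affine functions of the law of $L$. We will show that
\begin{equation}\label{eq:exp}
\begin{gathered}
\sup_r\big|\pp[L\le r]-F_N(r)+aF_N'(r)-bF_N''(r)\big|\le Q^C/N,\\
|a|\le Q^CN^{-1/3},\qquad |b|\le Q^CN^{-2/3}.
\end{gathered}
\end{equation}
Then \eqref{eq:edge} follows by replacing $r$ with $r+a$ and using Lemma \ref{lem:gauss}(b).

\subsubsection{Matrices with a Gaussian component}

Suppose first that $H=\e^{-T/2}X+\sqrt{1-\e^{-T}}\,G$ with $Q^{-3}\le T\le1/2$. Run three solutions of \eqref{eq:dbm} with the same Brownian motions, started from $X$ and from independent Gaussian matrices $G_1,G_2$. Let $\mu^{(2)}$ be the last one, and consider
\[
N^{2/3}(\mu_1^{(2)}(T)-2)-\eta(G_2).
\]
This variable is independent of $(X,G_1)$. By the reversibility and rotation invariance of the matrix Ornstein--Uhlenbeck process, it has the law of $\Xi$, and we denote it by $\Xi$.

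In Theorem \ref{thm:LX} with $k=1$, we may replace $K_T(\gamma_1,\cdot)$ by $K_T(2,\cdot)=f'$ at a cost $Q^CN^{-5/3}$. By rigidity and Taylor's formula, $\zeta(X)=\sum_jf'(\gamma_j)(\lambda_j(X)-\gamma_j)+O(Q^C/N)$, and likewise for $G_1$ and $G_2$. So, w.o.p.,
\begin{equation}\label{eq:split}
L=\Xi+\eta(X)+O(Q^C/N),\qquad L_G=\Xi+\eta(G_1)+O(Q^C/N).
\end{equation}
All these variables have polynomially bounded moments and are $O(Q^C)$ w.o.p. By independence,
\begin{equation}\label{eq:aveta}
a=\ee\eta(X)-\ee\eta(G)+O(Q^C/N),\qquad v=\Var\eta(X)-\Var\eta(G)+O(Q^C/N).
\end{equation}
This gives the bounds on $a$ and $b$.

Let $|\xi|\le M^5$. By \eqref{eq:split}, $\varphi_\Xi\varphi_{\eta(G)}=\varphi_{L_G}+O(|\xi|Q^C/N)$. By Taylor's formula and \eqref{eq:aveta}, $\varphi_{\eta(X)}/\varphi_{\eta(G)}=1+\ii a\xi-b\xi^2+O(|\xi|Q^C/N)$. Therefore
\[
\varphi_\Xi(\xi)\varphi_{\eta(X)}(\xi)=\varphi_{L_G}(\xi)(1+\ii a\xi-b\xi^2)+O(|\xi|Q^C/N).
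\]
For $M^5\le|\xi|\le N$, both main terms are negligible by Lemma \ref{lem:gauss}. The function $F_N-aF_N'+bF_N''$ is $Q^C$-Lipschitz. Esseen's smoothing inequality \cite[XVI.3]{Fe}, with cutoff $N$, now shows that it is within $Q^C/N$ of the distribution function of $\Xi+\eta(X)$. The Lipschitz bound also absorbs the error in \eqref{eq:split}, and \eqref{eq:exp} follows.

\subsubsection{The coefficients for Wigner matrices}

Suppose in addition that $X$ is a Wigner matrix. We claim that
\begin{equation}\label{eq:lss}
\begin{aligned}
\ee\zeta(X)-\ee\zeta(G)&=\e^{-2T}s_4(X)+O(Q^CN^{-1/2}),\\
\Var\zeta(X)-\Var\zeta(G)&=2\e^{-2T}s_4(X)+O(Q^CN^{-1/2}).
\end{aligned}
\end{equation}
Computations of this kind are standard \cite{LP}, and the mean appears in \cite{LX} for fixed $T$. We give the proof because $T$ may be small here.

Let $X_\theta=\sqrt\theta X+\sqrt{1-\theta}\,G$. Let $\mathcal F$ be either $\zeta$ or $(\zeta-c)^2$, where $c$ is frozen at the current value of $\ee\zeta(X_\theta)$. The cumulant expansion, with \eqref{eq:duh} for the remainder, gives
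\[
\frac{\dd}{\dd\theta}\ee\mathcal F(X_\theta)=\sum_\alpha\Big(\frac{\sqrt\theta\,\kappa_3(x_\alpha)}{4N^{3/2}}\ee\partial_\alpha^3\mathcal F+\frac{\theta\,\kappa_4(x_\alpha)}{12N^2}\ee\partial_\alpha^4\mathcal F\Big)+O(Q^CN^{-1/2}).
\]
The diagonal $\alpha$ contribute only to the error. With overwhelming probability,
\[
\partial_\alpha^p\zeta=-2\sinh(T/2)(-1)^pp!\Tr\big[R^2E_\alpha(RE_\alpha)^{p-1}\big],\qquad R=(X_\theta-z_T)^{-1}.
\]

Let $\alpha$ belong to the entry $(i,j)$ with $i\ne j$. Each monomial in $\partial_\alpha^3\zeta$ and in $\partial_\alpha\zeta\,\partial_\alpha^2\zeta$ is a product of three entries of $R$ or $R^2$, of which one or three are off-diagonal. By \eqref{eq:iso}, up to an error $Q^C/N$ we may drop the second kind, and replace the diagonal entries in the first kind by constants. For fixed $i$, the remaining sum over $j\ne i$ is $O(Q^C)$, again by \eqref{eq:iso}. So the third order terms total $O(Q^CN^{-1/2})$.

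Next, $\msc(z_T)=-\e^{-T/2}$, $2\sinh(T/2)\msc'(z_T)=\e^{-T/2}$, $\Tr E_\alpha^2=1$ and $\Tr E_\alpha^4=1/2$. So, up to errors $Q^CN^{-1/2}$,
\[
\partial_\alpha\zeta=\partial_\alpha^3\zeta=0,\qquad \partial_\alpha^2\zeta=2\e^{-T},\qquad \partial_\alpha^4\zeta=12\e^{-2T}.
\]
To the same precision, $\ee\partial_\alpha^4\mathcal F$ is $12\e^{-2T}$ for the first choice of $\mathcal F$ and $24\e^{-2T}$ for the second. Integrating in $\theta$ proves \eqref{eq:lss}.

Since $\e^{-2T}s_4(X)=s_4(H)$, we conclude from \eqref{eq:aveta} that
\begin{equation}\label{eq:ab}
a=s_4N^{-1/3}+O(Q^CN^{-5/6}),\qquad b=\big(s_4+\tfrac12s_4^2\big)N^{-2/3}+O(Q^C/N).
\end{equation}

\subsubsection{General matrices}

Apply Theorem \ref{thm:extra} to $H_0=H$ with $\K=\{1\}$. Each $H_j$ with $j\ge1$ satisfies \eqref{eq:exp}, with coefficients $a_j$ and $b_j$. On the scale of $L$, the displacements in part (i) are $O(Q^CN^{-4/3})$, and the Lipschitz bound absorbs them. So by part (ii), the first line of \eqref{eq:exp} holds for $H$ with the coefficients $\sum c_ja_j$ and $\sum c_jb_j$.

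Apply part (ii) also to the functions defining $a$ and $b$, truncated at $|L|\le Q$. This shows that the two sums equal $a$ and $b$ up to $O(Q^C/N)$, which proves \eqref{eq:exp}. For a Wigner matrix, part (iii) shows that \eqref{eq:ab} passes to $H$, and \eqref{eq:av} follows.

Finally, suppose that $L-c$ and $L_G$ are at Kolmogorov--Smirnov distance $d\le1/2$ for some $c\in\rr$. Both $L$ and $L_G$ are $O(M)$ w.o.p., so $|c|\le CM$ and $|v|\le CM^2d+N^{-10}$. If $|s_4|$ is bounded below, \eqref{eq:av} gives $d\ge N^{-2/3-\eps}$. \qed

\subsection{Proof of Theorem \ref{thm:gap}}

Apply Theorem \ref{thm:main} with $t=0$ and $\K=\{k,k+1\}$. The two gaps then differ by at most $CN^{-1+\eps}/(N\rho_k)$, outside an event of probability $N^{-2}$. The upper bound follows from Lemma \ref{lem:gauss}(a).

For the lower bound, apply \eqref{eq:av} to $H$ and to $-H$. This gives
\[
\ee[\lambda_1-\lambda_N]-\ee[\mu_1-\mu_N]=2s_4/N+o(1/N).
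\]
By rigidity, the means of the $k$th gaps differ by at most $CMd_k/(N\rho_k)+N^{-10}$. Summing over $k$ yields $\max_kd_k\ge c/(MN)$. \qed

\subsection{Proof of Theorem \ref{thm:min}}

Let $\cN_H(x)$ count the indices $k$ in the given set for which $\lambda_k-\lambda_{k+1}\le xN^{-3/2}$. We use two results of \cite{FTW}.

First, the points $N^{3/2}(\mu_k-\mu_{k+1})$ converge to a Poisson process with mean $x^2/16$ on $[0,x]$. This is \cite[Theorem 1]{FTW} in our normalization. Second, let
\[
Z_{N,p}=\int_{\rr^{N-p}}\e^{-\sum_iq_iy_i^2/2}\prod_{i<j}|y_i-y_j|^{q_iq_j}\,\dd y,
\]
where $p$ of the charges $q_i$ equal $2$ and the others equal $1$. Then $Z_{N,p}=4^{-p}Z_{N,0}$ by \cite[Section 3]{FTW}.

The variables $y=\sqrt{N/2}\,\mu$ have the density corresponding to $p=0$. Replace a pair of neighboring particles by a double charge at their midpoint. This can only increase the Gaussian weight and the interaction with the other particles. So the expected number of ordered $p$-tuples of disjoint neighboring pairs, with all gaps at most $xN^{-3/2}$, is at most
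\[
N^{2p}\,\frac{Z_{N,p}}{Z_{N,0}}\Big(\int_0^{x/(\sqrt2N)}u\,\dd u\Big)^p=\Big(\frac{x^2}{16}\Big)^p.
\]
Treating even and odd $k$ separately, we see that all exponential moments of $\cN_G(x)$ are bounded uniformly in $N$.

The binomial moment $S_p^H(x):=\ee\binom{\cN_H(x)}p$ is a sum of at most $N^p$ probabilities, each involving $p$ gaps. Apply Theorem \ref{thm:main} with $t=0$ and $D=p+1$ to each of them. The gaps change by at most $CN^{-5/3+\eps}$. Hence, with $h=N^{-1/7}$,
\[
S_p^G(x-h)-N^{-1}\le S_p^H(x)\le S_p^G(x+h)+N^{-1}.
\]
By the Poisson limit, $\pp[\cN_G(x+h)\ne\cN_G(x-h)]\to0$. Together with the moment bounds, this gives $S_p^H(x)-S_p^G(x)\to0$ for each $p$.

The Bonferroni inequalities give $|\pp[\cN_H(x)=0]-\sum_{j<p}(-1)^jS_j^H(x)|\le S_p^H(x)$, and likewise for $G$. Moreover $S_p^G(x)\le C_x2^{-p}$. Letting $N\to\infty$ and then $p\to\infty$, we obtain
\[
\pp[\cN_H(x)=0]-\pp[\cN_G(x)=0]\to0 .
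\]
For the full set of indices, the second probability tends to $\e^{-x^2/16}$. \qed

\end{document}
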